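\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}

\begin{document}
\title[Static black hole uniqueness]{Static black hole uniqueness with arbitrary interior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in every dimension that a globally hyperbolic static Einstein--Maxwell spacetime with an asymptotically flat end, whose curvature is bounded on bounded sets, is either a Reissner--Nordstr\"om exterior or a Majumdar--Papapetrou spacetime generated by a measure with divergent Wolff potential. Nothing is assumed about the horizon, the other ends or the topology. The extremal solutions are classified without the curvature bound.
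\end{abstract}

\maketitle

\section{Introduction}

The uniqueness of static black holes is one of the basic rigidity phenomena in general relativity. It goes back to Israel \cite{Is67,Is68}, who characterized the Schwarzschild and Reissner--Nordstr\"om spacetimes under strong assumptions on the level sets of the lapse function. We begin with the equations and the asymptotic conditions.

\begin{definition}
A \emph{static Einstein--Maxwell system} $(M,g,V,E,B)$ consists of a connected, possibly incomplete, Riemannian manifold $(M,g)$ without boundary of dimension $n\geq3$, a positive function $V$, a $1$-form $E$ and a $2$-form $B$, all smooth, such that
\begin{gather}
\Ric=\frac{\nabla^2V}{V}+\frac{|E|^2g-(n-1)E\otimes E}{n-2}+2B\circ B-\frac{|B|^2}{n-1}\,g,\label{Eq: Ricci}\\
\Delta V=\Big(|E|^2+\frac{|B|^2}{n-1}\Big)V,\label{Eq: lapse}\\
\dd(VE)=0,\quad \dv E=0,\quad \dd B=0,\quad \dv(VB)=0,\quad B(E^\sharp,\cdot)=0.\label{Eq: Maxwell}
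\end{gather}
Here $(B\circ B)_{ij}=B_{ik}B_j{}^k$ and $|B|^2=B_{ij}B^{ij}$.
\end{definition}

These are the Einstein--Maxwell equations for the metric $-V^2\dd t^2+g$ on $\R\times M$ and the Maxwell field $c_nVE\wedge\dd t+B$, where $c_n^2=\frac{n-1}{2(n-2)}$. Below, $\omega$ is the area of the unit sphere $\mathbb S^{n-1}$, and $w=O_k(|x|^{-s})$ means that $\partial^jw=O(|x|^{-s-j})$ for $0\leq j\leq k$.

\begin{definition}
An \emph{asymptotically flat end} of $(M,g)$ is an open subset $\mathcal E$ with a diffeomorphism $x:\mathcal E\to\R^n\setminus\bar B_1$ such that the scalar curvature is integrable at infinity and $g_{ij}-\delta_{ij}=O_2(|x|^{-\tau})$ for some $\tau>\frac{n-2}2$. For a static Einstein--Maxwell system we also require $V-1=O_2(|x|^{-\tau})$ and $E,B=O_1(|x|^{-\tau-1})$. The \emph{mass} and the \emph{charge} are
\[
m=\frac{1}{2(n-1)\omega}\lim_{r\to\infty}\int_{S_r}(\partial_jg_{ij}-\partial_ig_{jj})\frac{x_i}{|x|},\qquad
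q=-\frac1{(n-2)\omega}\int_{S_r}E(\nu),
\]
where $S_r=\{|x|=r\}$ and $\nu$ is its outward unit normal.
\end{definition}

There are two families of model solutions, both with $B=0$. For $m>|q|$, the \emph{Reissner--Nordstr\"om system} is given on $(r_+,\infty)\times\mathbb S^{n-1}$ by
\[
V^2=1-\frac{2m}{r^{n-2}}+\frac{q^2}{r^{2n-4}},\qquad g=\frac{\dd r^2}{V^2}+r^2g_{\mathbb S^{n-1}},\qquad VE=\dd\Big(\frac q{r^{n-2}}\Big),
\]
where $r_+$ is the largest zero of $V^2$. For a finite Borel measure $\mu\geq0$ on $\R^n$ with compact support, the \emph{Majumdar--Papapetrou system of $\mu$} is given on $\R^n\setminus\supp\mu$ by
\[
U(y)=1+\int\frac{\dd\mu(z)}{|y-z|^{n-2}},\qquad g=U^{\frac2{n-2}}g_{euc},\qquad V=U^{-1},\qquad E=\pm\,\dd\log U.
\]
It has $m=|q|=\mu(\R^n)$. The zero measure gives Minkowski spacetime, and finite sums of point masses give the standard multi-black hole solutions.

Many works have weakened Israel's assumptions. For $n=3$, Bunting and Masood-ul-Alam \cite{BM87} allowed disconnected horizons by applying the positive mass theorem to a conformal double. Ruback \cite{Ru88} and Masood-ul-Alam \cite{Ma92} extended this method to the charged case. Degenerate horizons were treated by Chru\'sciel \cite{Ch99}, Chru\'sciel--Nadirashvili \cite{CN95} and Chru\'sciel--Tod \cite{CT07}, and Chru\'sciel--Galloway \cite{CG10} removed an analyticity hypothesis. In vacuum, Anderson \cite{An00} and Reiris \cite{Re18} relaxed asymptotic flatness while keeping a compactness assumption on the horizon. For $n\geq4$, the non-degenerate case is due to Gibbons--Ida--Shiromizu \cite{GIS02} and, with magnetic fields, to Kunduri--Lucietti \cite{KL18}; see also \cite{Ro06}. The extremal case $m=|q|$ was left open in \cite{KL18}, and Lucietti \cite{Lu21} settled it for suitably regular degenerate horizons through an analysis of their near-horizon geometry. Recently Hirsch--Zhang \cite{HZ26} classified extremal three-dimensional initial data, not necessarily static, with finitely many ends which are asymptotically flat or cylindrical. See also Raulot \cite{Ra26} for spin manifolds.

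The uniqueness theorems for charged black holes describe the interior in advance. Typically the horizon is compact and regular, and the slice is compact apart from finitely many ends of prescribed type. These are real restrictions. For instance, when $n\geq4$ even the standard multi-black hole solutions need not have smooth horizons \cite{CR07}. In this paper we ask whether uniqueness follows from the absence of naked singularities and of curvature blow-up alone. The first of these conditions has the following standard form.

\begin{definition}
A static Einstein--Maxwell system is \emph{globally hyperbolic} if its \emph{optical metric} $V^{-2}g$ is complete.
\end{definition}

This is equivalent to global hyperbolicity of $-V^2\dd t^2+g$; see \cite{Sa05}. When $n=3$, a duality rotation transforms every globally hyperbolic system with an asymptotically flat end into one with $B=0$ (Lemma \ref{Lem: duality}). All statements for $n=3$ are understood after this rotation. Our main result is the following.

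\begin{theorem}\label{Thm: main1}
Let $(M,g,V,E,B)$ be a globally hyperbolic static Einstein--Maxwell system with an asymptotically flat end. Assume that the curvature of $g$ is bounded on each bounded subset of $(M,g)$. Then the system is isometric to
\begin{itemize}
\item a Reissner--Nordstr\"om system with $m>|q|$, or
\item the Majumdar--Papapetrou system of a measure $\mu$ satisfying
\begin{equation}\label{Eq: Wolff 1}
\int_0^1\mu(B_r(y))^{\frac1{n-2}}\,\frac{\dd r}r=\infty\quad\mbox{for all }y\in\supp\mu.
\end{equation}
\end{itemize}
Conversely, all these systems satisfy the hypotheses. If the curvature of $g$ is bounded on all of $M$, then in the second case $\mu$ is a finite sum of point masses.
\end{theorem}

\begin{remark}
The Kretschmann scalar of the spacetime is $|\Rm_g|^2+4V^{-2}|\nabla^2V|^2$. By the field equations, it is bounded on a set exactly when $\Rm_g$ is. Global hyperbolicity cannot be omitted, since otherwise any asymptotically flat end would qualify.
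\end{remark}

In the extremal case we can also dispense with the curvature bound.

\begin{theorem}\label{Thm: main2}
Let $(M,g,V,E,B)$ be a globally hyperbolic static Einstein--Maxwell system with an asymptotically flat end. Then $M$ is simply connected and $m\geq|q|$. Equality holds if and only if the system is isometric to the Majumdar--Papapetrou system of a measure $\mu$ satisfying
\begin{equation}\label{Eq: Wolff 2}
\int_0^1\Big(\frac{\mu(B_r(y))}{r^{n-2}}\Big)^{\frac{n-1}{n-2}}\dd r=\infty\quad\mbox{for all }y\in\supp\mu.
\end{equation}
Every measure satisfying \eqref{Eq: Wolff 2} occurs.
\end{theorem}

\begin{remark}
Condition \eqref{Eq: Wolff 1} forces $\supp\mu$ to have Hausdorff dimension zero, but $\mu$ need not have any atoms. An example is the uniform measure on a Cantor set whose $k$-th generation consists of $2^k$ intervals of length $\exp(-2^k)$. Condition \eqref{Eq: Wolff 2} allows dimensions up to $\frac{(n-2)^2}{n-1}$, and Ahlfors regular measures attain this value. Thus the curvature bound cannot simply be deleted from Theorem \ref{Thm: main1}. We do not know whether it is needed when $m>|q|$.
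\end{remark}

Theorem \ref{Thm: main1} contains the following statement about complete manifolds. Here the horizon may be noncompact or have infinitely many components, and the remaining ends are arbitrary.

\begin{corollary}\label{Cor: complete}
Let $(\bar M,g)$ be a Riemannian manifold with possibly empty boundary which is complete as a metric space. Let $V\in C^\infty(\bar M)$ be positive in the interior $M$ and zero on the boundary. If $(M,g,V,E,B)$ is a static Einstein--Maxwell system with an asymptotically flat end, then it is one of the systems listed in Theorem \ref{Thm: main1}.
\end{corollary}

The proof of Theorem \ref{Thm: main2} uses only comparison geometry. Theorem \ref{Thm: main1} also uses the inequality in the positive mass theorem with arbitrary ends, stated as Theorem \ref{Thm: PMT} below. For non-spin manifolds with $n\geq8$, this input comes from the recent preprints \cite{BHHSZ,BW26}.

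In both proofs we meet an incomplete conformal metric of zero mass, and we study it through complete metrics obtained by adding a constant to the conformal factor. This device is taken from the work of Bi--Zhu \cite{BZ25} on the mass-capacity inequality. See also Bi \cite{Bi26} for the equality case of that inequality without spin.

\subsection*{Arrangements}
In Section \ref{Sec: inequality} we show that the focusing of light rays makes the interior small enough for integration by parts, which gives $m\geq|q|$. Section \ref{Sec: extremal} treats the equality case and proves Theorem \ref{Thm: main2}. In Section \ref{Sec: horizon} we construct a smooth horizon from the curvature bound. Section \ref{Sec: subextremal} deals with $m>|q|$ and contains the proofs of Theorem \ref{Thm: main1} and Corollary \ref{Cor: complete}. The conformal computations are collected in Appendix \ref{App: A}.

\section{The mass-charge inequality}\label{Sec: inequality}

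Let $(M,g,V,E,B)$ be a static Einstein--Maxwell system with an asymptotically flat end. Equations \eqref{Eq: Ricci} and \eqref{Eq: lapse} give
\begin{gather}
\Ric-\frac{\nabla^2V}V+\frac{\Delta V}Vg=\frac{n-1}{n-2}\big(|E|^2g-E\otimes E\big)+2B\circ B\geq0,\label{Eq: substatic}\\
R=\frac{n-1}{n-2}|E|^2+|B|^2.\label{Eq: scalar}
\end{gather}
Unless indicated otherwise, norms, derivatives and integrals refer to $g$.

Let $\rho$ be the optical distance from a point, or from a compact hypersurface on a chosen side. Consider the optical geodesics $\gamma_\xi$ realizing this distance, parametrized by $\rho$. Here $\xi$ ranges over the unit sphere or over the hypersurface, with area measure $\dd\xi$. Before the cut locus we write the $g$-area element of the level sets of $\rho$ as $J(\rho,\xi)\,\dd\xi$. Then
\begin{equation}\label{Eq: volume}
\dd v_g=VJ\,\dd\rho\,\dd\xi.
\end{equation}
We also put $\eta(\rho,\xi)=\int_0^\rho V(\gamma_\xi(s))^2\,\dd s$, which is an affine parameter of the corresponding light ray.

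The first lemma is the Raychaudhuri inequality in the form used in \cite{Br13,BF23}.

\begin{lemma}\label{Lem: concavity}
Along each $\gamma_\xi$, up to the cut point, $J^{\frac1{n-1}}$ is a concave function of $\eta$.
\end{lemma}
\begin{proof}
The level sets $\Sigma$ of $\rho$ move with velocity $V\nu$, where $\nu$ is their $g$-unit normal. Let $A$ and $H$ be their second fundamental form and mean curvature. Using $\Delta V=\Delta_\Sigma V+\nabla^2V(\nu,\nu)+H\partial_\nu V$ and \eqref{Eq: substatic}, we get
\[
\partial_\rho H=-\Delta_\Sigma V-\big(|A|^2+\Ric(\nu,\nu)\big)V\leq H\partial_\nu V-\frac{VH^2}{n-1}.
\]
Since $\partial_\rho V=V\partial_\nu V$ and $\partial_\rho\log J=VH$, the function $\theta=H/V$ satisfies
\[
\partial_\eta\log J=\theta,\qquad\partial_\eta\theta\leq-\frac{\theta^2}{n-1}.
\]
This is the asserted concavity.
\end{proof}

Fix $r_0$ so large that $S_{r_0}$ has positive mean curvature with respect to the outward normal. For $r\geq r_0$ put
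\[
M_r=M\setminus\{|x|>r\}.
\]
For the rest of this section, $\rho$ is the optical distance from $S_{r_0}$ on $M_{r_0}$. Along the inward geodesics, $J^{\frac1{n-1}}$ starts from $1$ with $\eta$-derivative at most $-1/L$, for some constant $L>0$. By Lemma \ref{Lem: concavity} we have $0<J^{\frac1{n-1}}\leq1-\eta/L$. Hence
\begin{equation}\label{Eq: focusing}
J\leq1\quad\mbox{and}\quad\eta\leq L\quad\mbox{up to the cut point}.
\end{equation}
From now on we assume that the system is globally hyperbolic.

\begin{proposition}\label{Prop: interior}
We have $\int_{M_{r_0}}V<\infty$. Moreover, there are Lipschitz functions $\varphi_j:M\to[0,1]$, equal to $1$ on $\{|x|\geq r_0\}$ and increasing to $1$ on $M$, such that $\supp\varphi_j\cap M_{r_0}$ is compact and
\begin{equation}\label{Eq: cutoff}
\int_M(V+V^2)|\nabla\varphi_j|^2\to0\quad\mbox{as }j\to\infty.
\end{equation}
\end{proposition}
\begin{proof}
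Since the optical metric is complete, the sets $\{\rho\leq t\}$ are compact and the minimizing geodesics $\gamma_\xi$ cover $M_{r_0}$. From \eqref{Eq: volume} and \eqref{Eq: focusing} we obtain
\[
\int_{M_{r_0}}V=\iint V^2J\,\dd\rho\,\dd\xi\leq L|S_{r_0}|,\qquad
\int_{\{\rho\leq t\}}V^{-1}\leq t|S_{r_0}|.
\]
By the Cauchy--Schwarz inequality, $\vol\{\rho\leq t\}\leq(Lt)^{1/2}|S_{r_0}|$. Put $\varphi_j=\min\{1,(2-\rho/j)_+\}$ on $M_{r_0}$. As $|\nabla\rho|=V^{-1}$, we have
\[
\int V|\nabla\varphi_j|^2\leq\frac{2|S_{r_0}|}j,\qquad\int V^2|\nabla\varphi_j|^2\leq\frac{(2Lj)^{1/2}|S_{r_0}|}{j^2}.\qedhere
\]
\end{proof}

The next statement is an instance of topological censorship; compare \cite{Ga95}.

\begin{corollary}\label{Cor: simply connected}
$M$ is simply connected.
\end{corollary}
\begin{proof}
The universal cover is again a globally hyperbolic system. Since $\mathcal E$ is simply connected, its preimage consists of $|\pi_1(M)|$ disjoint copies, and $V$ has infinite integral over each of them. Applying Proposition \ref{Prop: interior} to one copy, we see that there is no other.
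\end{proof}

In dimension three we use the following known reduction; see \cite{He94}. Write $B=*H$ for a $1$-form $H$. The equations become
\begin{gather*}
\Ric=\frac{\nabla^2V}V+(|E|^2+|H|^2)g-2E\otimes E-2H\otimes H,\qquad\Delta V=(|E|^2+|H|^2)V,\\
\dd(VE)=\dd(VH)=0,\qquad\dv E=\dv H=0,\qquad E\wedge H=0.
\end{gather*}
They are invariant under constant rotations of the pair $(E,H)$, which are called duality rotations.

\begin{lemma}\label{Lem: duality}
If $n=3$, then $B=0$ after a duality rotation.
\end{lemma}
\begin{proof}
This is clear if $E\equiv0$. Otherwise $H=\lambda E$ on a ball where $E\neq0$. The equations give $\dd\lambda\wedge E=0$ and $\langle\dd\lambda,E\rangle=0$, so $\lambda$ is constant there. On $M$ we can write $V(H-\lambda E)=\dd\chi$ with $\dv(V^{-1}\nabla\chi)=0$. By unique continuation $\chi$ is constant. Thus $H=\lambda E$ everywhere, and a rotation removes $H$.
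\end{proof}

By Corollary \ref{Cor: simply connected} there is a function $\psi$ with $\dd\psi=VE$. We normalize it so that $\psi=O_2(|x|^{-\tau})$. Put
\[
f_\pm=V\pm\psi.
\]
Since $\dv(V\nabla\psi)=2\langle\nabla V,\nabla\psi\rangle$, equation \eqref{Eq: lapse} yields the identity
\begin{equation}\label{Eq: divergence}
\dv(V\nabla f_\pm)=|\nabla f_\pm|^2+\frac{V^2|B|^2}{n-1}.
\end{equation}
Kunduri--Lucietti \cite{KL18} used it to prove the next two statements for a compact interior with regular horizon. Proposition \ref{Prop: interior} takes the place of their boundary conditions. Note that $f_\pm$ is not known to be bounded at this point.

\begin{lemma}\label{Lem: maximum}
Let $f$ be $f_+$ or $f_-$. Then $\sup_{M_r}f=\max_{S_r}f$ for every $r\geq r_0$. Consequently, either $f\equiv1$ or $f<1$ on $M$.
\end{lemma}
\begin{proof}
Take $c>\max_{S_r}f$. Let $\chi=\min\{(f-c)_+,1\}$ on $M_r$ and $\chi=0$ elsewhere. We test \eqref{Eq: divergence} with the compactly supported function $\varphi_j^2\chi$. Since $\langle\nabla f,\nabla\chi\rangle\geq0$, we obtain
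\[
\int\varphi_j^2\chi|\nabla f|^2\leq2\int\varphi_j\chi V|\nabla f||\nabla\varphi_j|.
\]
Hence
\[
\int\varphi_j^2\chi|\nabla f|^2\leq4\int V^2|\nabla\varphi_j|^2\to0.
\]
So $f$ is locally constant on $M_r\cap\{f>c\}$. Each component of this set is then open and closed in $M$, and so the set is empty. This proves the first claim. Letting $r\to\infty$ gives $f\leq1$, and the strong maximum principle gives the alternative.
\end{proof}

\begin{proposition}\label{Prop: mass charge}
We have
\[
(n-2)\omega\,(m\mp q)=\int_M\Big(|\nabla f_\pm|^2+\frac{V^2|B|^2}{n-1}\Big).
\]
In particular $m\geq|q|$. If $m=|q|$, then $B=0$ and one of $f_\pm$ is identically $1$. If $m>|q|$, then $V+|\psi|<1$ on $M$.
\end{proposition}
\begin{proof}
For $r>r_0$, identity \eqref{Eq: divergence} gives
\[
\int_{M_r}\varphi_j^2\Big(|\nabla f_\pm|^2+\frac{V^2|B|^2}{n-1}\Big)=\int_{S_r}V\partial_\nu f_\pm-2\int\varphi_jV\langle\nabla\varphi_j,\nabla f_\pm\rangle.
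\]
By the Cauchy--Schwarz inequality and \eqref{Eq: cutoff}, the left side is bounded in $j$, and therefore the last integral tends to zero. As $r\to\infty$, the boundary integral tends to $(n-2)\omega(m\mp q)$ by Lemma \ref{Lem: Komar} and the definition of $q$. This proves the formula. The remaining claims follow from it, from \eqref{Eq: divergence} and from Lemma \ref{Lem: maximum}.
\end{proof}

\section{Rigidity in the extremal case}\label{Sec: extremal}

In this section the system is globally hyperbolic and $m=|q|$. Replacing $E$ by $-E$ if necessary, we have $V+\psi\equiv1$ and $B=0$. Put
\[
U=V^{-1},\qquad h=V^{\frac2{n-2}}g.
\]
Then $E=\dd\log U$, and $U\geq1$ by Lemma \ref{Lem: maximum}. By Lemma \ref{Lem: MP}, the metric $h$ is Ricci-flat and $U$ is $h$-harmonic. In general $h$ is incomplete, so neither the positive mass theorem nor the Bishop--Gromov theorem applies to it directly.

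\subsection{The flatness}
We approximate $h$ by complete optical metrics. The argument is a Bishop--Gromov comparison of the kind developed in \cite{BF23}.

\begin{proposition}\label{Prop: flat}
The metric $h$ is flat.
\end{proposition}
\begin{proof}
For $0<\varepsilon\leq1$ define
\[
U_\varepsilon=1+\varepsilon(U-1),\qquad g_\varepsilon=U_\varepsilon^{\frac2{n-2}}h,\qquad V_\varepsilon=U_\varepsilon^{-1}\leq1.
\]
By Lemma \ref{Lem: MP}, $(M,g_\varepsilon,V_\varepsilon,\dd\log U_\varepsilon,0)$ is a static Einstein--Maxwell system, and $\mathcal E$ is an asymptotically flat end of it. Its optical metric is $U_\varepsilon^{2(n-1)/(n-2)}h$, which is complete because $U_\varepsilon\geq\varepsilon U$. As $\varepsilon\to0$, both $g_\varepsilon$ and the optical metric converge to $h$ smoothly on compact sets.

Fix $p\in M$ and a positive number $s$ smaller than the injectivity radius of $h$ at $p$. Let $\rho_\varepsilon$, $J_\varepsilon$ and $\eta_\varepsilon$ be the quantities of Section \ref{Sec: inequality} for the new system, based at $p$. By Lemma \ref{Lem: concavity}, the ratio $J_\varepsilon/\eta_\varepsilon^{n-1}$ is nonincreasing along minimizing geodesics. Also $\eta_\varepsilon(\rho,\xi)\leq\rho$, since $V_\varepsilon\leq1$. So for $\rho\geq s$, up to the cut point,
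\[
J_\varepsilon(\rho,\xi)\leq\rho^{n-1}\frac{J_\varepsilon(s,\xi)}{\eta_\varepsilon(s,\xi)^{n-1}}.
\]
By \eqref{Eq: volume}, it follows that
\[
\int_{\{\rho_\varepsilon\leq t\}}V_\varepsilon^{-1}\,\dd v_{g_\varepsilon}\leq C_\varepsilon+\frac{t^n}n\int_{\mathbb S^{n-1}}\frac{J_\varepsilon(s,\xi)}{\eta_\varepsilon(s,\xi)^{n-1}}\,\dd\xi.
\]
Asymptotic flatness shows that the left side is at least $(1-o(1))\,\omega t^n/n$ as $t\to\infty$. Hence
\[
\omega\leq\int_{\mathbb S^{n-1}}\frac{J_\varepsilon(s,\xi)}{\eta_\varepsilon(s,\xi)^{n-1}}\,\dd\xi.
\]
This inequality involves only a fixed compact neighborhood of $p$. Letting $\varepsilon\to0$, we find that the $h$-geodesic sphere of radius $s$ about $p$ has area at least $\omega s^{n-1}$. Since $\Ric_h=0$, the equality case of Bishop's inequality shows that $h$ is flat near $p$.
\end{proof}

\subsection{The underlying space}

\begin{proposition}\label{Prop: underlying space}
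There is a compact set $S\subset\R^n$ such that $(M,h)$ is isometric to $\R^n\setminus S$. Under this isometry, $U=1+\int|\cdot-z|^{2-n}\,\dd\mu(z)$ for a finite measure $\mu\geq0$ supported in $S$.
\end{proposition}
\begin{proof}
As $(M,h)$ is flat and simply connected, there is a local isometry $\Psi:(M,h)\to\R^n$. The components of $\dd\Psi$ are $h$-parallel, so $\partial^2\Psi=O(|x|^{-\tau-1})$ on $\mathcal E$. After composing $\Psi$ with an orthogonal map, we therefore have $\Psi(x)=x+o(|x|)$. In particular $\Psi$ is proper on $\{|x|\geq r_0\}$. Since $V\leq1$, Proposition \ref{Prop: interior} gives
\begin{equation}\label{Eq: h estimates}
\vol_h(M_{r_0})=\int_{M_{r_0}}V^{\frac n{n-2}}<\infty,\qquad\int|\nabla\varphi_j|_h^2\,\dd v_h=\int V|\nabla\varphi_j|^2\to0.
\end{equation}

Let $N(y)$ be the number of points of $\Psi^{-1}(y)$. By the area formula,
\begin{equation}\label{Eq: multiplicity}
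\int_{B_t}N\,\dd y=\vol_h\Psi^{-1}(B_t)=(1+o(1))|B_t|\quad\mbox{as }t\to\infty.
\end{equation}
So $N$ is locally integrable. Let $X_i$ be the $h$-parallel vector field with $\dd\Psi(X_i)=\partial_i$, and let $\zeta\in C_c^\infty(\R^n)$. The function $\varphi_j\cdot(\zeta\circ\Psi)$ has compact support, so its derivative along $X_i$ has integral zero. Thus
\[
\Big|\int\varphi_j\,(\partial_i\zeta)\circ\Psi\,\dd v_h\Big|\leq\sup|\zeta|\int_{M_{r_0}}|\nabla\varphi_j|_h\,\dd v_h,
\]
and the right side tends to zero by \eqref{Eq: h estimates}. We conclude that $\int N\partial_i\zeta\,\dd y=0$. Hence $N$ is constant almost everywhere, and the constant is $1$ by \eqref{Eq: multiplicity}. Since $\Psi$ is an open map, it is injective.

Let $S=\R^n\setminus\Psi(M)$, which is closed. The image of $\{|x|\geq r_0\}$ is closed and unbounded, and its boundary lies in the compact set $\Psi(S_{r_0})$. It therefore contains the complement of a ball, and $S$ is compact. The functions $1-\varphi_j\circ\Psi^{-1}$, extended by $1$ on $S$, have compact support and equal $1$ near $S$. By \eqref{Eq: h estimates}, $S$ has zero Newtonian capacity. Hence $U-1$ extends to a nonnegative superharmonic function on $\R^n$, see \cite[Chapter 5]{AG01}. It tends to zero at infinity, so the Riesz decomposition theorem gives the formula for $U$.
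\end{proof}

\subsection{The completeness}
It remains to decide which measures occur. Completeness of conformal metrics has been characterized by Wolff potentials in related problems, see \cite{La05,Ka24}. In our case a direct proof is available.

\begin{lemma}\label{Lem: Wolff}
Let $S\subset\R^n$ be compact, let $\mu\geq0$ be a finite measure supported in $S$, and let $U=1+\int|\cdot-z|^{2-n}\,\dd\mu(z)$. For $0<\beta<\frac n{n-2}$, the metric $U^{2\beta}g_{euc}$ is complete on $\R^n\setminus S$ if and only if
\[
W_\beta(y):=\int_0^1\Big(\frac{\mu(B_r(y))}{r^{n-2}}\Big)^\beta\dd r=\infty\quad\mbox{for all }y\in S.
\]
In that case $S=\supp\mu$. If moreover $\beta\geq\frac1{n-2}$, then $\dim_HS\leq n-2-\frac1\beta$, and so $\R^n\setminus S$ is connected.
\end{lemma}
\begin{proof}
Since $U\geq1$, a divergent curve of finite length converges to some $y\in S$. If $|y'-y|=r$, then $U(y')\geq(2r)^{2-n}\mu(B_r(y))$. The curve meets all small spheres about $y$, so $W_\beta(y)<\infty$. This proves that the condition is sufficient.

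Conversely, suppose $W_\beta(y)<\infty$ for some $y\in S$. Put $a_j=2^{j(n-2)}\mu(B_{2^{-j}}(y))$ for $j\geq0$, so that $\sum_j2^{-j}a_j^\beta<\infty$. Let $k\geq1$ and $A_k=B_{2^{-k}}(y)\setminus B_{2^{-k-1}}(y)$. On $A_k$, the potential of the part of $\mu$ outside $B_{2^{1-k}}(y)$ is at most $C(1+\sum_{j\leq k}a_j)$. Since $\beta(n-2)<n$, Minkowski's inequality (or Jensen's, if $\beta<1$) shows that the $\beta$-th power of the potential of the remaining part has mean at most $Ca_{k-1}^\beta$ on $A_k$. We also have
\[
\Big(\sum_{j\leq k}a_j\Big)^\beta\leq C\max_{j\leq k}2^{\frac{k-j}2}a_j^\beta\leq C\sum_{j\leq k}2^{\frac{k-j}2}a_j^\beta.
\]
Fix $r_1>1+\operatorname{diam}S$. As $U^\beta$ is locally integrable, summation over $k$ gives
\[
\int_{\mathbb S^{n-1}}\int_0^{r_1}U(y+r\xi)^\beta\,\dd r\,\dd\xi\leq C+C\sum_k2^{-k}\sum_{j\leq k}2^{\frac{k-j}2}a_j^\beta<\infty.
\]
Choose $\xi$ for which the inner integral is finite, and follow the segment from $y+r_1\xi$ towards $y$ until it first meets $S$. This is a divergent curve of finite length.

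Finally, suppose that $W_\beta=\infty$ on $S$. Then clearly $S=\supp\mu$. For every $s>n-2-\frac1\beta$ we have $\limsup_{r\to0}r^{-s}\mu(B_r(y))=\infty$ at all $y\in S$. The Vitali covering lemma then gives $\mathcal H^s(S)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm: main2}}
\begin{proof}[Proof of Theorem \ref{Thm: main2}]
Simple connectedness and the inequality are Corollary \ref{Cor: simply connected} and Proposition \ref{Prop: mass charge}. Suppose $m=|q|$. By Proposition \ref{Prop: underlying space}, the optical metric is $U^{2\beta}g_{euc}$ on $\R^n\setminus S$ with $\beta=\frac{n-1}{n-2}$. Lemma \ref{Lem: Wolff} gives $S=\supp\mu$ and \eqref{Eq: Wolff 2}. Conversely, by Lemmas \ref{Lem: MP} and \ref{Lem: Wolff}, any measure satisfying \eqref{Eq: Wolff 2} defines a globally hyperbolic system, and this system has $m=|q|$.
\end{proof}

\section{Regularity of the horizon}\label{Sec: horizon}

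In this section we assume the hypotheses of Theorem \ref{Thm: main1}. Let $\bar M$ be the metric completion of $(M,g)$ and let $Z=\bar M\setminus M$. We show that $Z$ is a smooth non-degenerate horizon. As in the regularity theory for smooth horizons \cite{Ch05}, we pass to the Riemannian version of the spacetime.

\begin{proposition}\label{Prop: horizon}
At each point of $Z$, the function $V$ tends to zero and $|\nabla V|$ has a positive limit. If $Z\neq\emptyset$, then the double $\tilde M$ of $\bar M$ along $Z$ is a smooth manifold on which $g$ is a smooth complete metric. The odd extension of $V$ and the even extension of $\psi$ are smooth on $\tilde M$.
\end{proposition}

\begin{proof}
Fix $p\in Z$ and put $\mathcal U_\delta=\{y\in M:\dist(y,p)<\delta\}$. By \eqref{Eq: scalar} and \eqref{Eq: Ricci}, on $\mathcal U_1$ we have
\begin{equation}\label{Eq: bounds}
|\Rm|+|E|+|B|+V^{-1}|\nabla^2V|\leq C.
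\end{equation}

\medskip\noindent\emph{Step 1: the limits of $V$ and $|\nabla V|$.}
Any two points of $\mathcal U_\delta$ are joined in $\mathcal U_{3\delta}$ by curves whose lengths are arbitrarily close to their distance. Along such curves, \eqref{Eq: bounds} is a linear differential inequality for the pair $(V,\nabla V)$. By Gronwall's lemma, $V^2+|\nabla V|^2$ lies between two positive constants on $\mathcal U_{1/3}$. It follows that $V$, $|\nabla V|$ and $\psi$ are Lipschitz near $p$, and so they extend continuously to $p$. There is a curve of finite length converging to $p$. Its optical length is infinite, so $V(p)=0$. Hence $\kappa:=|\nabla V|(p)>0$.

\medskip\noindent\emph{Step 2: a collar.}
Choose $\delta$ so that $\kappa/2\leq|\nabla V|\leq2\kappa$ on $\mathcal U_\delta$. There the field $X=\nabla V/|\nabla V|^2$ satisfies $X(V)=1$, $|X|\leq2/\kappa$ and $|\nabla X|\leq CV$. Fix $t_0>0$ much smaller than $\kappa\delta$. Since $V=0$ on $Z$, the flow lines of $X$ through points near $p$ exist and stay in $\mathcal U_\delta$ for all values $0<V\leq2t_0$.

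Let $\pi$ be the projection to the level set $\{V=t_0\}$ along these lines. It is Lipschitz near $p$, so it extends continuously to a neighborhood of $p$ in $\bar M$. Take a small coordinate ball $D$ about $\pi(p)$ in the level set, with coordinates $y$. The flow gives coordinates $(t,y)\in(0,t_0]\times D$ on $M$ with $t=V$ and $X=\partial_t$. In these coordinates
\[
g=\lambda^2\dd t^2+\gamma_t,\qquad\lambda=|\nabla V|^{-1},
\]
where $\gamma_t$ is a metric on $D$. Since $|\partial_tg|=|\mathcal L_Xg|\leq Ct$, the metric $g$ is uniformly equivalent to the product metric. So the parametrization extends to a Lipschitz map $[0,t_0]\times D\to\bar M$. Near $p$ it has the Lipschitz inverse $(V,\pi)$. Thus $\bar M$ is a manifold with boundary $Z=\{t=0\}$ near $p$.

By \eqref{Eq: bounds} we have $|\partial\lambda|\leq Ct$. Therefore $\lambda(0,\cdot)$ is constant on $D$, and
\begin{equation}\label{Eq: lambda}
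|\lambda^2-\kappa^{-2}|+t|\partial\lambda|\leq Ct^2.
\end{equation}

\medskip\noindent\emph{Step 3: the coefficients of $g$ are Lipschitz.}
On $M\times\R$ consider the Riemannian metric and the $2$-forms
\[
G=g+V^2\dd\theta^2,\qquad F_1=VE\wedge\dd\theta,\qquad F_2=B.
\]
The field equations say that $F_1$ and $F_2$ are closed and coclosed, and that
\begin{equation}\label{Eq: Euclidean}
\Ric_G=T(F_2)-c_n^2\,T(F_1),\qquad T(F)=2F\circ F-\frac{|F|^2}{n-1}G.
\end{equation}
The components of $\Rm_G$ are those of $\Rm_g$ and of $V^{-1}\nabla^2V$. So $\Rm_G$, $F_1$ and $F_2$ are bounded over $\mathcal U_1$. Over the collar, interior elliptic estimates give
\begin{equation}\label{Eq: derivative}
|\nabla\Rm_G|\leq Ct^{-1}.
\end{equation}
We recall the argument. Since $V$ is Lipschitz and vanishes on $Z$, the $G$-ball of radius $ct$ about a point with $V=t$ is relatively compact, for a small fixed $c>0$. Pull it back by the exponential map and rescale it to unit size. In harmonic coordinates the metric is bounded in $W^{2,p}$ for all $p<\infty$ \cite{JK82}. The equations for $(G,F_1,F_2)$ are elliptic in these coordinates, so all derivatives of the metric are bounded on a smaller ball. Now apply the linear Schauder estimates to the Weitzenb\"ock equations
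\[
\nabla^*\nabla F_i=\Rm_G*F_i,\qquad\nabla^*\nabla\Rm_G=\Rm_G*\Rm_G+\nabla^2\Ric_G,
\]
where universal contractions are suppressed. At the original scale, the first gives $|\nabla^kF_i|\leq C_kt^{-k}$, and the second then gives \eqref{Eq: derivative}.

The slices $\{\theta=\mathrm{const}\}$ are totally geodesic, so \eqref{Eq: derivative} implies $|\nabla(V^{-1}\nabla^2V)|\leq Ct^{-1}$. Hence $|\nabla^3V|\leq C$ and $|\nabla^2X|\leq C$. Let $\Gamma$ denote the Christoffel symbols of $g$ in the coordinates $(t,y)$. Then $\partial_t\Gamma$ is the Lie derivative of the connection along $X$, which is the bounded tensor $\nabla^2X+\Rm_g*X$. Integrating from $t=t_0$, we see that $\Gamma$ is bounded. Thus $\lambda$ and $\gamma_t$ are Lipschitz in $(t,y)$.

\medskip\noindent\emph{Step 4: smoothness.}
Take $\theta$ modulo $2\pi/\kappa$ and put $z=te^{i\kappa\theta}\in\mathbb C$. Then
\[
G=\kappa^{-2}|\dd z|^2+(\lambda^2-\kappa^{-2})\,\dd t^2+\gamma_t.
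\]
By Step 3 and \eqref{Eq: lambda}, $G$ extends to a Lipschitz metric on $\{|z|<t_0\}\times D$. Near a point of the axis $\{z=0\}$, choose $G$-harmonic coordinates. They are of class $W^{2,p}$, so in these coordinates $G\in W^{1,p}$, for all $p<\infty$. Off the axis, \eqref{Eq: Euclidean} takes the form
\[
\partial_a(G^{ab}\partial_bG_{ij})=Q_{ij}(G,\partial G,F_1,F_2),
\]
where $Q$ is quadratic in $(\partial G,F_1,F_2)$. The axis has codimension two, so it has zero $2$-capacity. Hence this equation and the equations $\dd F_i=\dd^*F_i=0$ hold weakly across the axis. Elliptic regularity gives $G\in W^{2,p}$ and $F_i\in W^{1,p}$. By bootstrapping, $G$ and $F_i$ are smooth in harmonic coordinates.

Isometries and Killing fields of a smooth metric are smooth. So the field $K=\partial_\theta$ and the reflection $z\mapsto\bar z$ are smooth for this smooth structure. The fixed point set $P=\{\operatorname{Im}z=0\}$ of the reflection is then a smooth hypersurface. With its induced metric, $P$ is the double of the collar along $\{t=0\}$. The normal component of $K$ along $P$ is the odd extension of $V$. Off the axis, the restriction of $-\iota_KF_1$ to $P$ is the differential of the even extension of $\psi$, which is Lipschitz. So both extensions are smooth.

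The smooth structures obtained at different points of $Z$ are compatible, because their transition maps are isometries. Finally, $\tilde M$ is complete because $\bar M$ is.
\end{proof}

If $Z=\emptyset$, then $g$ is complete and we put $\tilde M=M$.

\section{Rigidity in the subextremal case}\label{Sec: subextremal}

\subsection{Limits of metrics with small mass}
We use the following form of the positive mass theorem.

\begin{theorem}\label{Thm: PMT}
Let $(N,\gamma)$ be a complete connected orientable Riemannian manifold without boundary, of dimension $n\geq3$ and with nonnegative scalar curvature. Then every asymptotically flat end of $(N,\gamma)$ has nonnegative mass. No condition is imposed on the other ends.
\end{theorem}

This is proved for $n\leq7$ in \cite{LUY24,LLU23,Zh23}, for spin manifolds in \cite{BC05,CZ24}, and for $n\leq19$ in \cite[Theorem 1.3]{BHHSZ}. In arbitrary dimension it follows from Brendle--Wang \cite[Corollary 1.6]{BW26}, who treat positive scalar curvature and asymptotically Schwarzschild ends. The general case reduces to theirs by the density theorem of \cite{LLU23}, which holds in all dimensions, and a small conformal change by a strictly superharmonic factor.

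The next two lemmas adapt the deformation argument of Schoen--Yau \cite{SY79}; for arbitrary ends compare \cite{Zh23}. Let $\mathcal H$ be the space of functions $v\in H^1_{loc}(N)$ such that $\nabla v\in L^2(N)$ and $v$ belongs to $L^{\frac{2n}{n-2}}$ near the infinity of a given asymptotically flat end $\mathcal E$. By the Sobolev inequality on the end and the Poincar\'e inequality on bounded domains, $\mathcal H$ is a Hilbert space with norm $\|\nabla v\|_{L^2}$. Moreover, for each compact $K\subset N$ there is a constant $\Lambda$ with
\begin{equation}\label{Eq: Poincare}
\int_Kv^2\leq\Lambda\int_N|\nabla v|^2\quad\mbox{for all }v\in\mathcal H.
\end{equation}
We can choose $\Lambda$ uniformly for all metrics that are uniformly equivalent on a fixed connected open set containing $K$ and a neighborhood of infinity in $\mathcal E$.

\begin{lemma}\label{Lem: mass bound}
Let $(N,\gamma)$ be complete, connected and orientable, with an asymptotically flat end. Let $f$ be a smooth function supported in the interior of $K$ such that $R_\gamma\geq f$ on $N$ and $\Lambda\sup|f|\leq1$. Then
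\[
2(n-1)\omega\,m(\gamma)\geq\int f-\Lambda\int f^2.
\]
\end{lemma}
\begin{proof}
Put $A=\frac{4(n-1)}{n-2}>4$. Choose a smooth function $\zeta\geq0$, supported in $K$ and positive on $\supp f$. Let $f_\sigma=f-\sigma\zeta$, where $\sigma>0$ is so small that $\Lambda\sup|f_\sigma|\leq2$. By \eqref{Eq: Poincare}, the functional
\[
I(v)=A\int|\nabla v|^2+\int f_\sigma(1+v)^2
\]
is strictly convex and coercive on $\mathcal H$, and $I\geq\int f_\sigma-\Lambda\int f_\sigma^2$. Let $v$ be its minimizer. Since $|1+v|-1$ is also a minimizer, $w=1+v$ is nonnegative. It solves $-A\Delta w+f_\sigma w=0$, so it is smooth and positive.

Near infinity $v$ is harmonic and tends to zero. Comparison with $|x|^{-s}$ and the Schauder estimates give $v=O_2(|x|^{-s})$ for any $0<s<n-2$. We test the Euler--Lagrange equation with $v$, and with functions that vanish near infinity and equal $1$ outside the end. This gives
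\[
I(v)=\int f_\sigma w=A\lim_{r\to\infty}\int_{S_r}\partial_\nu w.
\]

For $\delta>0$, the metric $\big(\frac{w+\delta}{1+\delta}\big)^{\frac4{n-2}}\gamma$ is complete. Its scalar curvature has the sign of
\[
-A\Delta w+R_\gamma(w+\delta)=(R_\gamma-f)w+\sigma\zeta w+\delta R_\gamma.
\]
This is nonnegative outside $\supp f$. On $\supp f$ it is at least $\sigma\zeta w+\delta f$, which is positive for small $\delta$. By Theorem \ref{Thm: PMT} and \eqref{Eq: mass change},
\[
0\leq m(\gamma)-\frac{I(v)}{2(n-1)\omega(1+\delta)}.
\]
Let $\delta\to0$ and then $\sigma\to0$.
\end{proof}

\begin{lemma}\label{Lem: limit}
Let $\gamma_\varepsilon$, $0<\varepsilon\leq1$, be complete metrics of nonnegative scalar curvature on a connected orientable manifold $N$. Suppose that they have a common asymptotically flat end $\mathcal E$, and that $m(\gamma_\varepsilon)\to0$ as $\varepsilon\to0$. Let $\Omega\supset\mathcal E$ be a connected open set on which $\gamma_\varepsilon$ converges to a Riemannian metric $\gamma_0$, smoothly on compact sets and uniformly near the infinity of $\mathcal E$. Then $\gamma_0$ is Ricci-flat.
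\end{lemma}
\begin{proof}
For compact $K\subset\Omega$, the constant $\Lambda$ is uniform for small $\varepsilon$. It remains uniform under small perturbations of the metrics in $K$.

First apply Lemma \ref{Lem: mass bound} to $\gamma_\varepsilon$ with $f=t\zeta R_{\gamma_\varepsilon}$, where $\zeta\in C_c^\infty(\Omega)$, $0\leq\zeta\leq1$, and $t>0$ is small. Letting $\varepsilon\to0$, we get $t\int\zeta R_{\gamma_0}\,\dd v_{\gamma_0}\leq Ct^2$. Since $R_{\gamma_0}\geq0$, it follows that $R_{\gamma_0}=0$.

Next let $k$ be a symmetric $2$-tensor with compact support in $\Omega$. For small $|t|$, apply the lemma to $\gamma_\varepsilon+tk$ with $f=R_{\gamma_\varepsilon+tk}-R_{\gamma_\varepsilon}$. The mass is unchanged and $|f|\leq C|t|$. Letting $\varepsilon\to0$ gives
\[
Ct^2\geq\int R_{\gamma_0+tk}\,\dd v_{\gamma_0+tk}=-t\int\langle\Ric_{\gamma_0},k\rangle\,\dd v_{\gamma_0}+O(t^2).
\]
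This holds for both signs of $t$ and for every $k$. Hence $\Ric_{\gamma_0}=0$.
\end{proof}

\subsection{The conformal double}
We now assume the hypotheses of Theorem \ref{Thm: main1} and $m>|q|$. The manifold $\tilde M$ of Section \ref{Sec: horizon} is orientable, since $M$ is simply connected. On $\tilde M$ define the smooth functions
\[
a=\frac{1+V+\psi}2,\qquad b=\frac{1+V-\psi}2.
\]
By Proposition \ref{Prop: mass charge} we have $|V|+|\psi|<1$ wherever $V\neq0$. So $a,b\geq0$ on $\tilde M$, and
\begin{equation}\label{Eq: ab}
0<V<a<1,\qquad0<V<b<1\qquad\mbox{on }M.
\end{equation}
The product $ab$ is the conformal factor of \cite{Ru88,Ma92,GIS02}.

\begin{proposition}\label{Prop: Ricci flat}
The metric $g_0=(ab)^{\frac2{n-2}}g$ on $M$ is Ricci-flat. Moreover, $B=0$ and $E=\dd\log(a/b)$.
\end{proposition}
\begin{proof}
For $0<\varepsilon\leq1$ define on $\tilde M$
\[
u_\varepsilon=\frac{\sqrt{(a+\varepsilon)(b+\varepsilon)}}{1+\varepsilon},\qquad\gamma_\varepsilon=u_\varepsilon^{\frac4{n-2}}g.
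\]
These metrics are smooth, and they are complete because $u_\varepsilon\geq\frac\varepsilon{1+\varepsilon}$.

On the second copy of $M$, where $V<0$, we define $E=V^{-1}\dd\psi$ and take $B$ to be the reflected form. Then \eqref{Eq: Ricci}--\eqref{Eq: Maxwell} hold on all of $\{V\neq0\}$. By Lemma \ref{Lem: scalar}, on this set we have
\begin{equation}\label{Eq: conformal scalar}
u_\varepsilon^{\frac4{n-2}}R_{\gamma_\varepsilon}=\frac{n-1}{n-2}\Big|E-\dd\log\frac{a+\varepsilon}{b+\varepsilon}\Big|^2+\Big(1-\frac V{n-2}\Big(\frac1{a+\varepsilon}+\frac1{b+\varepsilon}\Big)\Big)|B|^2.
\end{equation}
On $M$ this formula also holds for $\varepsilon=0$. If $n=3$, then $B=0$. If $n\geq4$, the coefficient of $|B|^2$ is positive, as observed in \cite{KL18}. This is clear where $V<0$, and it follows from \eqref{Eq: ab} where $V>0$. By continuity, $R_{\gamma_\varepsilon}\geq0$ on $\tilde M$.

On $\mathcal E$ we have $\partial u_\varepsilon=\frac{\partial V}{2(1+\varepsilon)}+O(|x|^{-2\tau-1})$. So \eqref{Eq: mass change} and Lemma \ref{Lem: Komar} give
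\[
m(\gamma_\varepsilon)=m-\frac m{1+\varepsilon}\to0.
\]
Lemma \ref{Lem: limit} with $\Omega=M$ shows that $g_0$ is Ricci-flat. The other two claims follow from \eqref{Eq: conformal scalar} with $\varepsilon=0$.
\end{proof}

\begin{proposition}\label{Prop: RN}
The system is isometric to the Reissner--Nordstr\"om system with parameters $m$ and $q$.
\end{proposition}
\begin{proof}
Define positive functions $\alpha=a^{-1}-1$ and $\beta=b^{-1}-1$ on $M$. Then
\[
V=a+b-1=ab(1-\alpha\beta),\qquad\psi=a-b=ab(\beta-\alpha).
\]
In particular $z=\sqrt{\alpha\beta}$ takes values in $(0,1)$. The equation $E=\dd\log(a/b)$ reads
\[
\frac{\dd a-\dd b}{a+b-1}=\frac{\dd a}a-\frac{\dd b}b,\qquad\mbox{that is,}\qquad\frac{\dd a}{a(1-a)}=\frac{\dd b}{b(1-b)}.
\]
Hence $\alpha$ and $\beta$ are constant multiples of $z$.

We compute the Ricci tensor of $h=V^{\frac2{n-2}}g=(1-z^2)^{\frac2{n-2}}g_0$ in two ways. By \eqref{Eq: Ricci h},
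\[
\Ric_h=\frac{n-1}{n-2}\cdot\frac{\dd V^2-\dd\psi^2}{V^2}=\frac{n-1}{n-2}\cdot\frac{4\,\dd z^2}{(1-z^2)^2},
\]
where $\dd z^2$ stands for $\dd z\otimes\dd z$. On the other hand, we can apply \eqref{Eq: conformal Ricci} to the Ricci-flat metric $g_0$ with $P=1-z^2$. For the rest of the proof, derivatives and norms refer to $g_0$. Comparing the two expressions gives
\[
\nabla^2(z^2)+\frac{\Delta(z^2)}{n-2}\,g_0=\frac{4(n-1)}{n-2}\,\dd z^2.
\]
Its trace is $\Delta(z^2)=2|\dd z|^2$. Substituting this back, we obtain
\[
(n-2)z\nabla^2z=n\,\dd z^2-|\dd z|^2g_0.
\]
Equivalently, $w=z^{-\frac2{n-2}}$ satisfies $\nabla^2w=\frac{|\dd w|^2}{2w}g_0$. It follows that $|\dd w|^2/w$ is constant. The constant is positive, since $z>0$ and $z\to0$ at infinity. Write it as $4/\ell^2$ with $\ell>0$, and put $\varrho=\ell\sqrt w$. Then
\[
|\dd\varrho|=1,\qquad\nabla^2(\varrho^2/2)=g_0,\qquad\varrho>\ell,\qquad\alpha=\alpha_0\varrho^{2-n},\qquad\beta=\beta_0\varrho^{2-n},
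\]
for positive constants with $\alpha_0\beta_0=\ell^{2n-4}$.

The optical metric is $g_0$ times a positive continuous function of $\varrho\in(\ell,\infty)$, and it is complete. So every flow line of $\nabla\varrho$ is defined for all $\varrho\in(\ell,\infty)$. Therefore
\[
M=(\ell,\infty)\times\Sigma,\qquad g_0=\dd\varrho^2+\varrho^2\sigma,
\]
where $(\Sigma,\sigma)$ is complete, connected and simply connected.

By Lemma \ref{Lem: maximum}, the function $\alpha\geq\frac12(1-f_+)$ has a positive lower bound on each $M_r$. Thus $\varrho$ is bounded on each $M_r$, and $|x|\to\infty$ along every flow line as $\varrho\to\infty$. In the end we have $\varrho\leq C|x|$, so the curvature of $g_0$ is $O(|x|^{-2-\tau})=o(\varrho^{-2})$. The sectional curvature of $g_0$ on planes tangent to $\Sigma$ is $\varrho^{-2}(K_\sigma-1)$. Hence $K_\sigma\equiv1$, and $\Sigma$ is the unit sphere.

Finally define $r$ by $r^{n-2}=\varrho^{n-2}(1+\alpha)(1+\beta)$. Then $\dd r/r=V\dd\varrho/\varrho$, and
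\[
g=\frac{\dd r^2}{V^2}+r^2\sigma,\qquad V^2=1-\frac{2(\alpha_0+\beta_0)}{r^{n-2}}+\frac{(\beta_0-\alpha_0)^2}{r^{2n-4}},\qquad\psi=\frac{\beta_0-\alpha_0}{r^{n-2}}.
\]
As $\varrho\to\ell$ we have $V\to0$, so $r$ ranges over $(r_+,\infty)$. By Lemma \ref{Lem: Komar} and the definition of $q$, we have $m=\alpha_0+\beta_0$ and $q=\beta_0-\alpha_0$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm: main1} and Corollary \ref{Cor: complete}}

\begin{proof}[Proof of Theorem \ref{Thm: main1}]
If $m>|q|$, we apply Proposition \ref{Prop: RN}. Otherwise $m=|q|$, and by Theorem \ref{Thm: main2} the system is the Majumdar--Papapetrou system of a measure $\mu$. In this case $|\nabla V|=V|E|$, and $E$ is bounded on bounded sets by \eqref{Eq: scalar}. So $Z=\emptyset$ by Proposition \ref{Prop: horizon}, which means that $g$ is complete. Lemma \ref{Lem: Wolff} with $\beta=\frac1{n-2}$ gives \eqref{Eq: Wolff 1}.

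Conversely, a Reissner--Nordstr\"om system with $m>|q|$ has bounded curvature. It is globally hyperbolic because $r_+$ is a simple zero of $V^2$. If $\mu$ satisfies \eqref{Eq: Wolff 1}, then $g$ is complete by Lemma \ref{Lem: Wolff}. Bounded sets are then relatively compact, and $V^{-2}g\geq g$ is complete.

Suppose now that $\mu$ satisfies \eqref{Eq: Wolff 1} and that the curvature is bounded on $M$. Let $S=\supp\mu$. By \eqref{Eq: scalar}, the function
\[
|E|_g=(n-2)\big|\nabla U^{-\frac1{n-2}}\big|_{g_{euc}}
\]
is bounded. The segment from a point $y'\notin S$ to a nearest point of $S$ has infinite $g$-length. The function $U^{-\frac1{n-2}}$ is Lipschitz along this segment, so it tends to zero at the endpoint. Hence $U(y')\geq c\dist(y',S)^{2-n}$ for a fixed $c>0$. For $y\in S$, the mean of $r^{n-2}U$ over $\partial B_r(y)$ is therefore at least $c$. As $r\to0$, this mean tends to $\mu(\{y\})$. So every point of $S$ is an atom of mass at least $c$, and $S$ is finite.
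\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor: complete}]
Bounded subsets of $M$ are relatively compact in $\bar M$, so the curvature hypothesis holds. We only need to prove that the optical metric is complete.

Let $\rho$ be the optical distance from $S_{r_0}$ on $M_{r_0}$. Let $t_*>0$ be the supremum of all $t$ for which $\{\rho\leq t\}$ is compact. It suffices to show that $t_*=\infty$, so suppose that $t_*$ is finite. Each point with $\rho<t_*$ is joined to $S_{r_0}$ by a minimizing optical geodesic. Estimate \eqref{Eq: focusing} did not use completeness, and it bounds the $g$-length of this geodesic:
\[
\int V\,\dd\rho\leq\Big(t_*\int V^2\,\dd\rho\Big)^{1/2}\leq(t_*L)^{1/2}.
\]
So $\{\rho<t_*\}$ lies in a compact subset of $\bar M$. Along the same geodesics we then have $|\partial_\rho\log V|\leq|\nabla V|\leq C$. Hence $V$ has a positive lower bound on $\{\rho<t_*\}$, and the closure $\{\rho\leq t_*\}$ of this set is compact in $M$. But then $\{\rho\leq t\}$ is compact for some $t>t_*$, a contradiction.
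\end{proof}

\appendix
\section{Some conformal computations}\label{App: A}

For a metric $\gamma$ and a positive function $P$, the conformal change of the Ricci tensor can be written as
\begin{equation}\label{Eq: conformal Ricci}
\Ric\big(P^{\frac2{n-2}}\gamma\big)=\Ric_\gamma-\frac{\nabla^2P}P+\frac{n-1}{n-2}\cdot\frac{\dd P\otimes\dd P}{P^2}-\frac{\Delta P}{(n-2)P}\,\gamma.
\end{equation}
For a static Einstein--Maxwell system and $h=V^{\frac2{n-2}}g$, this gives
\begin{equation}\label{Eq: Ricci h}
\Ric_h=\frac{n-1}{n-2}\Big(\frac{\dd V\otimes\dd V}{V^2}-E\otimes E\Big)+2B\circ B-\frac{|B|^2}{n-2}\,g.
\end{equation}
On an asymptotically flat end, suppose that $u-1=O_2(|x|^{-s})$ with $s>\frac{n-2}2$ and that $\Delta u$ is integrable. Then the definition of the mass gives
\begin{equation}\label{Eq: mass change}
m\big(u^{\frac4{n-2}}\gamma\big)=m(\gamma)-\frac2{(n-2)\omega}\lim_{r\to\infty}\int_{S_r}\partial_\nu u.
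\end{equation}

\begin{lemma}\label{Lem: MP}
Let $h$ be a metric and $U$ a positive function on $M$. Put $g=U^{\frac2{n-2}}h$, $V=U^{-1}$ and $E=\pm\dd\log U$. Then $(M,g,V,E,0)$ is a static Einstein--Maxwell system if and only if $\Ric_h=0$ and $\Delta_hU=0$.
\end{lemma}
\begin{proof}
We have $\dd(VE)=0$ and $\Delta_hU=\pm V^{-\frac n{n-2}}\dv E$. The equation $\dv E=0$ is equivalent to $\Delta V=|\nabla V|^2/V$, which is \eqref{Eq: lapse}. Given this, \eqref{Eq: conformal Ricci} with $P=V$ shows that \eqref{Eq: Ricci} is equivalent to $\Ric_h=0$.
\end{proof}

\begin{lemma}\label{Lem: Komar}
On an asymptotically flat end of a static Einstein--Maxwell system,
\[
\lim_{r\to\infty}\int_{S_r}\partial_\nu V=(n-2)\omega\,m.
\]
\end{lemma}
\begin{proof}
By \eqref{Eq: Ricci h}, $\Ric_h=O(|x|^{-2\tau-2})$. The mass of $h$ is a constant multiple of
\[
\lim_{r\to\infty}\int_{S_r}\Big(\Ric_h-\frac12R_hh\Big)(x,\nu),
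\]
see \cite{MT16}. This limit is zero because $2\tau>n-2$. Now apply \eqref{Eq: mass change} with $u=V^{1/2}$.
\end{proof}

\begin{lemma}\label{Lem: scalar}
Suppose that \eqref{Eq: Ricci}--\eqref{Eq: Maxwell} hold with $V\neq0$ and $\dd\psi=VE$. Let $a=c+\frac12(V+\psi)$ and $b=c+\frac12(V-\psi)$ be positive, where $c$ is a constant. Then $u=\sqrt{ab}$ satisfies
\[
R-\frac{4(n-1)}{n-2}\cdot\frac{\Delta u}u=\frac{n-1}{n-2}\Big|E-\dd\log\frac ab\Big|^2+\Big(1-\frac V{n-2}\Big(\frac1a+\frac1b\Big)\Big)|B|^2.
\]
\end{lemma}
\begin{proof}
Since $\Delta\psi=\langle\dd V,E\rangle$, equation \eqref{Eq: lapse} gives
\[
\Delta a=\langle E,\dd a\rangle+\frac{V|B|^2}{2(n-1)},\qquad\Delta b=-\langle E,\dd b\rangle+\frac{V|B|^2}{2(n-1)}.
\]
With $Y=\dd\log(a/b)$, it follows that
\[
\frac{\Delta u}u=\frac12\Big(\frac{\Delta a}a+\frac{\Delta b}b\Big)-\frac14|Y|^2=\frac12\langle E,Y\rangle-\frac14|Y|^2+\frac{V|B|^2}{4(n-1)}\Big(\frac1a+\frac1b\Big).
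\]
Combining this with \eqref{Eq: scalar} proves the formula.
\end{proof}

\end{document}
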